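\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,tcolorbox,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{Lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\emphd}[1]{\textbf{\textit{#1}}}
\renewcommand{\epsilon}{\varepsilon}

\title[Factor of iid 1-factorizations]{Factor of iid 1-Factorizations of Graphs\\ of Small Spectral Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for each $\epsilon>0$, every unimodular transitive graph of sufficiently large degree $\Delta$ and spectral radius at most $\Delta^{-\epsilon}$ has a factor of iid proper edge-coloring with exactly $\Delta$ colors. The graph need not be bipartite. In particular, every finitely generated nonamenable group has a Cayley graph with such a coloring. The result follows from a decomposition theorem: the edge set of the graph can be partitioned, as a factor of iid, into regular spanning forests.
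\end{abstract}

\maketitle

\section{Introduction}

Descriptive combinatorics asks which theorems about finite graphs stay true when the objects they produce must be Borel or measurable; see \cite{KM} for a survey. This paper is about proper edge-colorings that use no more colors than the degree demands. All our graphs are simple and of bounded degree.

A graph of maximum degree $\Delta$ needs at least $\Delta$ colors. By Vizing's theorem $\Delta+1$ colors suffice, and by K\H{o}nig's theorem $\Delta$ colors suffice for bipartite graphs. A Borel coloring of a Borel graph may need $2\Delta-1$ colors \cite{Marks}, but Vizing's bound is restored if one either restricts the growth or discards a null set:

\begin{theo}[Bernshteyn--Dhawan \cite{BD}; Greb\'ik--Pikhurko \cite{GP}, Greb\'ik \cite{Gre}]\label{theo:known}
Let $G$ be a Borel graph of maximum degree $\Delta$.
\begin{enumerate}[label=\upshape(\roman*)]
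\item If $G$ has subexponential growth, then it has a Borel proper $(\Delta+1)$-edge-coloring.
\item For each Borel probability measure on $V(G)$, the graph $G$ has a Borel proper $(\Delta+1)$-edge-coloring on a conull set.
\end{enumerate}
\end{theo}

We ask when the extra color can be removed. For a regular graph this amounts to a \emphd{1-factorization}, that is, a partition of the edges into perfect matchings. Some hypothesis is necessary, since Kun \cite{KunHall} found regular acyclic measure-preserving graphs without even one measurable perfect matching. We work with factors of iid.

\begin{defn}[Factors of iid]
Give the vertices of a connected vertex-transitive graph $G$ independent labels, uniform in $[0,1]$. A random structure on $G$ is a \emphd{factor of iid}, or \emphd{fiid}, if it is a measurable $\Aut(G)$-equivariant function of the labels. Its properties are required to hold almost surely.
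\end{defn}

A single label encodes infinitely many independent ones, so a construction may draw \emphd{fresh} labels countably many times. We assume throughout that $G$ is \emphd{unimodular}, i.e., satisfies the mass transport principle recalled in \S\ref{sec:tools}. Every Cayley graph is unimodular \cite[Chapter 8]{LP}.

\begin{defn}[Spectral radius]
The \emphd{spectral radius} of a $\Delta$-regular graph $G$ is $\rho(G)\coloneqq\|A_G\|/\Delta$, where $A_G$ is the adjacency operator on $\ell^2(V(G))$. The graph is \emphd{nonamenable} if $\rho(G)<1$.
\end{defn}

Nonamenability is enough to produce one color class:

\begin{theo}[Lyons--Nazarov \cite{LN}, Cs\'oka--Lippner \cite{CL}]\label{theo:LN}
Every nonamenable Cayley graph has a fiid perfect matching. In particular, so does the $d$-regular tree $\T_d$ for $d\geq3$.
\end{theo}

One cannot simply remove matchings one after another. The remaining graph may stop expanding, and the last two matchings typically form bi-infinite paths, which have no fiid proper $2$-edge-coloring. For bipartite graphs one can color all but an arbitrarily small fraction of the edges with $\Delta$ colors \cite{Toth,GreApprox}, and exact colorings are known for Euclidean lattices \cite{BHTlat,Wei}. Our main result gives exact colorings for a large class of nonamenable graphs:

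\begin{tcolorbox}
\begin{theo}[Fiid 1-factorizations]\label{theo:main}
For every $\epsilon>0$ there is $\Delta_0$ such that every unimodular transitive graph $G$ of degree $\Delta\geq\Delta_0$ with $\rho(G)\leq\Delta^{-\epsilon}$ has a fiid proper $\Delta$-edge-coloring.
\end{theo}
\end{tcolorbox}

Nothing is assumed about girth, odd cycles, or ends. For instance, an orientation with out-degrees at most $t$ gives $\|A_G\|\leq2\sqrt{t\Delta}$, so the theorem covers every planar unimodular transitive graph of large degree, including the regular triangulations of the hyperbolic plane. It also applies to every finitely generated nonamenable group, with suitable generators.

\begin{corl}\label{corl:groups}
Every finitely generated nonamenable group $\Gamma$ has a finite symmetric generating set $S\not\ni1$ whose Cayley graph has a fiid proper $|S|$-edge-coloring. Hence the Schreier graph of the Bernoulli shift $\Gamma\curvearrowright[0,1]^\Gamma$ with respect to $S$ has a Borel proper $|S|$-edge-coloring on a conull invariant set.
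\end{corl}

A \emphd{Schreier decoration} of a $2d$-regular graph is an orientation and $d$-coloring of its edges in which each vertex has one incoming and one outgoing edge of each color. Bencs, Hru\v{s}kov\'a, and T\'oth \cite{BHTlat,BHT} asked which transitive graphs have one as a factor of iid.

\begin{corl}\label{corl:Schreier}
If $G$ is as in Theorem~\ref{theo:main} and $\Delta$ is even, then $G$ has a fiid Schreier decoration.
\end{corl}

The closest earlier result is a finite one. Ferber and Jain \cite{FJ} proved that a $\Delta$-regular graph of even order has a 1-factorization if $\Delta$ is large and its nontrivial eigenvalues are at most $\Delta^{1-\epsilon}$ in absolute value. They cut the graph into regular bipartite pieces and apply K\H{o}nig's theorem, which is not available to us. Our pieces are forests:

\begin{tcolorbox}
\begin{theo}[Decomposition into regular forests]\label{theo:forests}
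For every $\epsilon>0$ there is $\Delta_0$ with the following property. If $G$ is a unimodular transitive graph of degree $\Delta\geq\Delta_0$ with $\rho(G)\leq\Delta^{-\epsilon}$, then there are integers $d_1,\dots,d_k\geq6$ and a fiid partition of $E(G)$ into spanning forests $T_1,\dots,T_k$ such that $T_j$ is $d_j$-regular. If $\Delta$ is even, all $d_j$ can be taken even.
\end{theo}
\end{tcolorbox}

Kun \cite{KunLLL} used the Lov\'asz Local Lemma to find fiid spanning forests of large minimum degree, and our proof begins with his idea. The new difficulty is to make all the degrees exactly right. We do this with augmenting paths, as in \cite{LN}, but the paths must stay inside sparse acyclic subgraphs, which need not inherit the spectral gap of $G$. We create a gap by moving a few edges at random. This step is inspired by the spectral gap argument of Chifan and Ioana \cite{CI}.

We also need to color the forests. The following statement was posed as a question by Lyons \cite[\S2]{Lyons}, and we include a full proof.

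\begin{theo}\label{theo:tree}
For $d\geq3$, the tree $\T_d$ has a fiid proper $d$-edge-coloring.
\end{theo}

Our method does not reach all nonamenable graphs. In particular, we do not know whether every nonamenable bipartite Cayley graph has a fiid 1-factorization.

In \S\ref{sec:deduce} we derive Theorem~\ref{theo:main} and its corollaries. Theorems~\ref{theo:forests} and~\ref{theo:tree} are proved in \S\ref{sec:forests} and \S\ref{sec:tree}.

\section{From Theorems \ref{theo:forests} and \ref{theo:tree} to Theorem \ref{theo:main}}\label{sec:deduce}

Take the forests $T_1,\dots,T_k$ of Theorem~\ref{theo:forests}. Every component of $T_j$ is a copy of $\T_{d_j}$. Color it by Theorem~\ref{theo:tree}, using fresh labels and a palette reserved for $T_j$. The rule is $\Aut(\T_{d_j})$-equivariant, so the result does not depend on how the component is identified with $\T_{d_j}$. This is a fiid proper edge-coloring with $\sum_jd_j=\Delta$ colors, which proves Theorem~\ref{theo:main}.

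By \cite[Proposition 4(i)]{BHT}, if $\T_d$ has a fiid proper $d$-edge-coloring, then $\T_{2d}$ has a fiid Schreier decoration. Decorating each $T_j$ in this way proves Corollary~\ref{corl:Schreier}.

For Corollary~\ref{corl:groups} we use an argument of Thom \cite{Thom}. Let $\Sigma\not\ni1$ be a finite symmetric generating set, let $\rho<1$ be the spectral radius of its Cayley graph, and let $p_n$ be the $n$-step distribution of simple random walk. The nonzero values of $p_n$ fall into $O(n)$ dyadic intervals. So there is a symmetric set $S_n$ of $p_n$-mass $\Omega(1/n)$ on which $p_n$ varies by a factor of at most $2$. The uniform measure on $S_n$ is pointwise at most $O(n)p_n$, so convolution with it has norm $O(n\rho^n)$. This forces $1/|S_n|=O(n\rho^n)$. Hence the Cayley graph of $S\coloneqq(S_n\cup\Sigma)\setminus\{1\}$ also has spectral radius $O(n\rho^n)$. Since $|S|\leq2|\Sigma|^n$ and $|S|\to\infty$, Theorem~\ref{theo:main} applies for large $n$, with $\epsilon$ depending only on $\Sigma$.

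\section{Proof of Theorem \ref{theo:forests}}\label{sec:forests}

\subsection{Tools}\label{sec:tools}

Let $G$ be a unimodular transitive graph of degree $\Delta$ with vertex set $V$, and fix $o\in V$. The \emphd{mass transport principle} says that $\sum_vt(o,v)=\sum_vt(v,o)$ for every $\Aut(G)$-invariant $t\colon V^2\to[0,\infty]$. We apply it to expectations of fiid quantities, often without comment.

The \emphd{density} of a fiid vertex set $U$ is $\P[o\in U]$. For a fiid family of finite objects, such as edges or paths, we mark one vertex in each object and define the density as the expected number of objects marked at $o$. By mass transport, the choice of marks does not matter.

The first layer of labels gives the vertices distinct real \emphd{names}. Using these, we can equivariantly attach independent fresh labels to edges and other finite objects. Suppose that each object in a fiid family conflicts with at most $D$ others. The \emphd{local minima}, i.e., the objects whose fresh label is smaller than those of all conflicting objects, form a conflict-free subfamily with at least a $1/(D+1)$ share of the density.

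For fiid functions $f,g\colon V\to\mathbb R$, put $\ip{f,g}\coloneqq\E f(o)g(o)$ and $\|f\|^2\coloneqq\ip{f,f}$. All such functions below are bounded. For a fiid subgraph $H$ and a function $\varphi$ on its edges, write $\int_H\varphi\coloneqq\frac12\E\sum_{o\in e\in H}\varphi(e)$, and define
\[
Q_H(f)\coloneqq\int_H(f(u)+f(v))^2=\ip{f,f\deg_H}+\ip{f,A_Hf},
\]
where $uv$ is the variable edge. If $H$ has maximum degree at most $D$, then $Q_H(f)\leq2D\|f\|^2$.

We shall declare some layers of labels, including the names, to be \emphd{old}. The next lemma is a conditional form of a bound from \cite{LN,BSV}.

\begin{Lemma}\label{lem:spec}
Let $H$ be a fiid subgraph determined by the old labels, with $\|A_H\|\leq\lambda$ on $\ell^2(V)$. If $f$ is fiid and $\E[f(o)\mid\old]=0$, then $\|A_Hf\|\leq\lambda\|f\|$.
\end{Lemma}

\begin{proof}
Condition on the old labels and take the Hoeffding decomposition $f(v)=\sum_Sf_S(v)$ with respect to the other labels. Here $S$ runs over the nonempty finite subsets of $V$, and terms with different $S$ are orthogonal. Let $F(v,s)$ be the sum of $f_S(v)$ over the sets $S$ in which $s$ has the smallest name. By orthogonality and mass transport,
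\[
\|f\|^2=\E\sum_sF(o,s)^2=\E\sum_vF(v,o)^2.
\]
The same identity holds for $A_Hf$, with $F(\cdot,s)$ replaced by $A_HF(\cdot,s)$. Now apply the $\ell^2$ bound to $F(\cdot,o)$.
\end{proof}

Taking the old labels to be a layer that $f$ does not use, we see that every fiid $f$ satisfies
\begin{equation}\label{eq:gap}
\|A_G(f-\E f(o))\|\leq\rho(G)\Delta\,\|f-\E f(o)\|,\qquad\text{and hence}\qquad Q_G(f)\geq(1-\rho(G))\Delta\|f\|^2.
\end{equation}

We use the Local Lemma in the following form.

\begin{theo}[Moser--Tardos \cite{MT}; see \cite{KunLLL,Ber} for infinite graphs]\label{theo:LLL}
Put iid finite-valued variables on the edges of $G$. Let $\mathcal B$ be an $\Aut(G)$-invariant family of events, each determined by a finite connected set of edges called its support, with finitely many events for each support. Let $x\colon\mathcal B\to(0,1/2]$ be invariant, with a finite sum over the events whose support contains a given edge. Suppose that for all $B\in\mathcal B$,
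\[
\P[B]\leq x(B)\prod\bigl\{1-x(B'):B'\neq B,\text{ the supports of $B$ and $B'$ share an edge}\bigr\}.
\]
Then there is a fiid assignment of the variables for which no event of $\mathcal B$ occurs.
\end{theo}

Indeed, the Moser--Tardos algorithm resamples $B$ at most $2x(B)$ times in expectation, so each variable stabilizes. To run it equivariantly, resample in each round the local minima among the occurring events with support of size at most $n$, where $n$ takes every value infinitely often.

The last tool is a version of the Lyons--Nazarov argument for prescribed degrees.

\begin{Lemma}\label{lem:factor}
Let $B\subseteq G$ be a fiid forest of maximum degree at most $D$, and let $y\colon V\to\{0,\dots,D\}$ be fiid. Suppose that for some $\kappa>0$, every fiid $f\colon V\to\{0,\pm1\}$ satisfies
\[
Q_B(f)\geq\kappa\|f\|^2\qquad\text{and}\qquad|\ip{f,y-\tfrac12\deg_B}|\leq\tfrac18Q_B(f).
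\]
Then there is a fiid subgraph $J\subseteq B$ with $\deg_J=y$.
\end{Lemma}

\begin{proof}
Let $J\subseteq B$ be fiid. A path in $B$ is \emph{augmenting} if its edges alternate between $J$ and $B\setminus J$ and switching them decreases $|\deg_J-y|$ at both ends. We claim that if there is no augmenting path of length at most $2n$, then
\begin{equation}\label{eq:decay}
\P[\deg_J(o)\neq y(o)]\leq(1+\kappa/(8D))^{-n}.
\end{equation}

Form a digraph on $V\times\{+,-\}$ with arcs $(u,+)\to(v,-)$ for $uv\in B\setminus J$ and $(u,-)\to(v,+)$ for $uv\in J$. Its \emph{sources} are the pairs $(v,+)$ with $\deg_J(v)<y(v)$ and $(v,-)$ with $\deg_J(v)>y(v)$. Let $W_j$ be the set of pairs reachable from a source in at most $j$ steps. If $W_n$ contained both $(v,+)$ and $(v,-)$, the two walks would combine into an alternating walk of length between $1$ and $2n$. Such a walk does not backtrack, so in the forest $B$ it is a path, and it is augmenting. Hence for $j\leq n$ we may define $f_j(v)=\pm1$ if $(v,\pm)\in W_j$, and $f_j(v)=0$ otherwise. Put $\mu_j\coloneqq\|f_j\|^2$.

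Fix $j<n$ and write $f=f_j$. Let $s=1$ on $J$ and $s=-1$ on $B\setminus J$. Since $\ip{f,\deg_J-y}\leq0$,
\[
\int_Bs(uv)(f(u)+f(v))=2\ip{f,\deg_J-\tfrac12\deg_B}\leq\tfrac14Q_B(f).
\]
If the integrand is negative on an edge, then one end, say $u$, has $f(u)=-s(uv)$, so $f_{j+1}(v)=-f(u)$. It follows that $f(v)=0$ and that the integrand equals $-1$. Such edges therefore have density at most $D(\mu_{j+1}-\mu_j)$. Since $|f(u)+f(v)|\geq\frac12(f(u)+f(v))^2$, the integral is at least $\frac12Q_B(f)-2D(\mu_{j+1}-\mu_j)$. Thus $\mu_{j+1}\geq(1+\kappa/(8D))\mu_j$, and \eqref{eq:decay} follows from $\mu_n\leq1$.

Now let $J_0=\varnothing$. To get $J_n$ from $J_{n-1}$, repeatedly switch the local minima among the augmenting paths of length at most $2n$, where two paths conflict if they meet. A vertex is an end of at most $D$ switched paths. So the process stabilizes at every edge, and the limit $J_n$ has no augmenting path of length at most $2n$. By \eqref{eq:decay}, the edges changed at stage $n$ have density at most $nD(1+\kappa/(8D))^{-(n-1)}$. By the Borel--Cantelli lemma, $J_n$ converges, and by \eqref{eq:decay} the limit has degree function $y$.
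\end{proof}

\subsection{Bins and channels}

Fix $\epsilon\in(0,1)$ and suppose that $\lambda\coloneqq\|A_G\|\leq\Delta^{1-\epsilon}$. For the rest of this section $\Delta$ is large, and implied constants depend only on $\epsilon$. Put $L\coloneqq\log\Delta$ and $\ell_0\coloneqq\lceil6/\epsilon\rceil$. Choose $m$ so that
\[
q\coloneqq m2^{m-1}\qquad\text{satisfies}\qquad L^{10}\leq r\coloneqq\Delta/q\leq4L^{10}.
\]
Then $m\leq2L$. We call the $k\coloneqq2^m$ vertices of the $m$-dimensional cube \emphd{bins} and its $q$ edges \emphd{channels}. Each edge of $G$ will be placed in a channel and later handed to one of the two bins of that channel. A uniformly random channel contains a given bin with probability $p\coloneqq m/q=2/k$. Note that
\[
\Delta p=mr=L^{O(1)}\qquad\text{and}\qquad\lambda p\leq\Delta^{-\epsilon}L^{O(1)}.
\]
Given an assignment of the edges to channels, let $B_i$ be the graph formed by the edges in channel $i$. For a bin $c$, let $H_c\coloneqq\bigcup_{i\ni c}B_i$.

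\begin{Lemma}\label{lem:first}
There is a fiid assignment such that:
\begin{enumerate}[label=\upshape(\alph*)]
\item $|\deg_{B_i}(v)-r|\leq r/L^4$ for all $v$ and $i$;
\item for each bin $c$, every cycle of length $\ell$ in $G$ has more than $\ell/\ell_0$ edges outside $H_c$;
\item for each edge $uv$ of $G$, at most $2\sqrt\Delta$ of the graphs $H_c$ contain a path from $u$ to $v$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We apply Theorem~\ref{theo:LLL} with uniformly random channels and three kinds of events. For each kind we bound the sum of $x(B)$ over the events whose support has an edge at a given vertex $w$. We use the estimate $(A_G^j)_{uv}\leq\|A_G1_u\|_2\,\lambda^{j-2}\,\|A_G1_v\|_2=\Delta\lambda^{j-2}$, valid for $j\geq2$.

\emph{Kind 1.} Condition (a) fails for a given pair $v,i$. The support consists of the edges at $v$. By Chernoff's bound the probability is at most $2e^{-L^2/3}$. We set $x(B)=\Delta^{-6}$. The sum at $w$ is at most $(\Delta+1)q\Delta^{-6}=o(1)$.

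\emph{Kind 2.} For a bin $c$, a cycle $C$ of length $\ell$, and a set $P$ of at least $\ell-\ell/\ell_0$ edges of $C$, we have $P\subseteq H_c$. The support is $C$, and we set $x(B)=2^\ell p^{|P|}$. For $\ell\geq3$ we have $p^{-\ell/\ell_0}\leq\Delta^{\epsilon\ell/6}\leq\Delta^{\epsilon(\ell-2)/2}$. So the sum at $w$ is at most
\[
\sum_{\ell\geq3}k\,\Delta\lambda^{\ell-2}\,4^\ell p^{\ell-\ell/\ell_0}\leq32\Delta p\sum_{\ell\geq3}\bigl(4\lambda p\,\Delta^{\epsilon/2}\bigr)^{\ell-2}=o(1).
\]

\emph{Kind 3.} Let $s\coloneqq\lceil\sqrt\Delta\rceil$. For an edge $uv$, bins $c_1,\dots,c_s$, and edge-disjoint $uv$-paths $P_1,\dots,P_s$ of length at most $\ell_0$, we have $P_j\subseteq H_{c_j}$ for all $j$. We disregard the order of the pairs $(c_j,P_j)$. The support is $\bigcup_jP_j$, and we set $x(B)=\prod_j(2p)^{|P_j|}$. For fixed $uv$, the sum of $(2p)^{|P|}$ over all pairs $(c,P)$ is at most
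\[
k\Bigl(2p+\sum_{j\geq2}\Delta\lambda^{j-2}(2p)^j\Bigr)=L^{O(1)}.
\]
So the sum at $w$ is at most $\Delta^{\ell_0+2}(L^{O(1)})^s/s!=o(1)$.

Altogether, the sum at $w$ is at most $1/2$. For each event $B$, there are $t$ vertices meeting all edges of its support, where $x(B)\geq2^t\P[B]$: take $t=1$ for the first kind, and the size of the support for the others. Since $1-x\geq4^{-x}$ on $[0,1/2]$, the product in Theorem~\ref{theo:LLL} is at least $2^{-t}$. So the theorem applies, and we obtain (a) and (b).

By (b), a path in $H_c$ between the ends of an edge of $G$ has length less than $\ell_0$. The graphs $H_c$ for $c$ on one side of the bipartition of the cube are edge-disjoint. Hence fewer than $s$ bins on each side join $u$ to $v$, which gives (c).
\end{proof}

\subsection{Making the channels expand}

Fix this assignment, and declare the labels used so far to be old. For fiid $f$, write $f_0\coloneqq\E[f\mid\old]$ and $f_1\coloneqq f-f_0$, so that $\|f\|^2=\|f_0\|^2+\|f_1\|^2$. Lemma~\ref{lem:spec} controls $f_1$ along $B_i$, but it says nothing about $f_0$. To control $f_0$ we add fresh random edges to $B_i$; on average, these see all of $G$. Let $\theta\coloneqq L^{-2}$.

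\begin{Lemma}\label{lem:second}
There is a fiid assignment, with corresponding graphs $B'_i$ and $H'_c$, such that:
\begin{enumerate}[label=\upshape(\alph*)]
\item every $H'_c$ is a forest;
\item $\deg_{B'_i}(v)=r+O(\theta r)$ and $\E[\deg_{B'_i}(v)\mid\old]=r+O(\theta^2r)$ for all $v$ and $i$;
\item $Q_{B'_i}(f)\geq\frac13\theta r\|f_0\|^2+\frac12r\|f_1\|^2$ for all $i$ and all fiid $f$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Say that an edge $e$ is \emph{blocked} for a channel $i$ if, for some bin $c\in i$, the ends of $e$ are joined by a path in $H_c$. In particular, the edges of $B_i$ are blocked for $i$. The joining path has length less than $\ell_0$, and $H_c$ has maximum degree at most $2mr$. So at each vertex only $L^{O(1)}$ edges are blocked for $i$. By Lemma~\ref{lem:first}(c), each edge is blocked for at most a fraction $2m\sqrt\Delta/q\leq\theta$ of the channels.

Independently of the others, each edge \emph{applies} with probability $\theta$ to a uniformly random channel. An edge $e\in B_{i'}$ that applies to $i$ moves to $i$, unless one of the following holds:
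\begin{enumerate}[label=(\arabic*)]
\item $e$ is blocked for $i$;
\item for some $c\in i$, the edge $e$ lies on a cycle formed by edges of $H_c$ and edges applying to channels that contain $c$;
\item at an end of $e$, more than $3\theta r$ edges apply to $i$, or more than $3\theta r$ edges of $B_{i'}$ apply.
\end{enumerate}
Each $H_c$ is a forest by Lemma~\ref{lem:first}(b), so (2) gives (a). By (3), at each vertex a channel gains at most $3\theta r$ edges and loses at most $3\theta r$ edges. This gives the first half of (b).

Condition on the old labels and on an edge $e=uv$ applying to a channel $i$ for which it is not blocked. By Chernoff's bound, (3) has probability $e^{-\Omega(\theta r)}$. If (2) holds, then the rest of the cycle is a $uv$-path with some number $j\geq1$ of edges outside $H_c$. By Lemma~\ref{lem:first}(b), its length is less than $(j+1)\ell_0\leq2j\ell_0$. There are at most $2^{2j\ell_0}$ choices for the length and for the positions of these $j$ edges. For each choice, the number of paths is bounded by an entry of a product of $j$ copies of $A_G$ and at most $2j\ell_0$ copies of $A_{H_c}$, and hence by $\lambda^j(2mr)^{2j\ell_0}$. Therefore (2) has probability at most
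\[
2\sum_{j\geq1}(\lambda p)^j(4mr)^{2j\ell_0}\leq\Delta^{-\epsilon}L^{O(1)}.
\]
We conclude that, whenever $e$ is not blocked for $i$,
\begin{equation}\label{eq:move}
(1-\theta)\,\theta/q\leq\P[e\text{ moves to }i\mid\old]\leq\theta/q.
\end{equation}
By our two bounds on blocked edges, the conditional expectations of the numbers of edges that $B_i$ gains and loses at $v$ are both $\theta r(1+O(\theta))$. With Lemma~\ref{lem:first}(a), this gives the second half of (b).

For (c), let $X$ and $Y$ be the graphs of edges lost and gained by $B_i$, so that $Q_{B'_i}=Q_{B_i}-Q_X+Q_Y$. Since $B_i$ is determined by the old labels, $Q_{B_i}(f)=Q_{B_i}(f_0)+Q_{B_i}(f_1)$. A forest of maximum degree at most $2r$ has adjacency norm at most $2\sqrt{2r}$, so Lemma~\ref{lem:spec} gives
\[
Q_{B_i}(f_1)\geq(1-o(1))\,r\|f_1\|^2.
\]
Both $X$ and $Y$ have maximum degree at most $3\theta r$, and each edge of $B_i$ is lost with conditional probability at most $\theta$. Hence
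\begin{align*}
Q_X(f)&\leq2Q_X(f_0)+2Q_X(f_1)\leq2\theta\,Q_{B_i}(f_0)+12\theta r\|f_1\|^2,\\
Q_Y(f)&\geq\tfrac12Q_Y(f_0)-Q_Y(f_1)\geq\tfrac12Q_Y(f_0)-6\theta r\|f_1\|^2.
\end{align*}
Finally, by \eqref{eq:move} and \eqref{eq:gap},
\[
Q_Y(f_0)\geq(1-\theta)\frac\theta q\Bigl(Q_G(f_0)-L^{O(1)}\|f_0\|^2\Bigr)\geq(1-o(1))\,\theta r\|f_0\|^2.
\]
Combining these estimates proves (c).
\end{proof}

\subsection{Balancing the bins}

Choose integers $d_c$, one for each bin, with $\sum_cd_c=\Delta$ and $|d_c-\Delta/k|\leq2$. Take them all even if $\Delta$ is even. Since $\Delta/k=mr/2$, they are all at least $6$.

We first decide, at each vertex $v$ separately, how many edges each channel should give to each of its bins. Put $n_i\coloneqq\deg_{B'_i}(v)$ and $s(c)\coloneqq\frac12\sum_{i\ni c}n_i-d_c$, so that $\sum_cs(c)=0$. Let $s_j$ be the function $s$ averaged over the first $j$ coordinates of the cube; thus $s_0=s$ and $s_m=0$. For a channel $i=cc'$ in direction $j$, define
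\[
y^\ast(c,i)\coloneqq\tfrac12n_i-\tfrac12\bigl(s_{j-1}(c)-s_{j-1}(c')\bigr)=\tfrac12n_i-\bigl(s_{j-1}(c)-s_j(c)\bigr).
\]
Then
\begin{equation}\label{eq:transport}
y^\ast(c,i)+y^\ast(c',i)=n_i\qquad\text{and}\qquad\sum_{i\ni c}y^\ast(c,i)=d_c.
\end{equation}
These equations describe a bipartite transportation problem with integer right-hand sides. So they have an integer solution $y$ that differs from $y^\ast$ by at most $1$ in every entry. Choose it by a fixed rule depending only on $(n_i)_i$, and denote it by $y_{c,i}(v)$.

Fix a channel $i=cc'$, and let $g\coloneqq y_{c,i}-\frac12\deg_{B'_i}$. The difference $y^\ast(c,i)-\frac12n_i$ is a linear combination of values of $s$, with fixed coefficients whose absolute values sum to $1$. So Lemma~\ref{lem:second}(b) gives the uniform bounds
\[
g=O(m\theta r)=o(r)\qquad\text{and}\qquad\E[g\mid\old]=O(m\theta^2r)=o(\theta r).
\]
Let $f\colon V\to\{0,\pm1\}$ be fiid, and let $f'$ be a conditionally independent copy of $f$ given the old labels. Then $\E|f_0(o)|\leq\|f\|^2$ and
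\[
\E|f_1(o)|\leq\E|f(o)-f'(o)|\leq\E(f(o)-f'(o))^2=2\|f_1\|^2.
\]
Therefore, by Lemma~\ref{lem:second}(c),
\[
|\ip{f,g}|\leq|\ip{f_0,\E[g\mid\old]}|+|\ip{f_1,g}|\leq o(\theta r)\|f\|^2+o(r)\|f_1\|^2\leq\tfrac18Q_{B'_i}(f).
\]
Lemma~\ref{lem:factor}, with $D=\lceil2r\rceil$ and $\kappa=\theta r/3$, now yields a fiid subgraph of $B'_i$ with degree function $y_{c,i}$. Give its edges to $c$ and the other edges of $B'_i$ to $c'$.

Do this for every channel, and let $T_c$ consist of the edges given to $c$. The graphs $T_c$ partition $E(G)$. By \eqref{eq:transport}, $T_c$ is $d_c$-regular, and it is a forest because $T_c\subseteq H'_c$. This proves Theorem~\ref{theo:forests}.

\section{Proof of Theorem \ref{theo:tree}}\label{sec:tree}

Deleting a perfect matching from $\T_d$ leaves copies of $\T_{d-1}$. So, by Theorem~\ref{theo:LN} applied repeatedly with fresh labels, it suffices to treat $d=3$; this reduction appears in \cite[\S2]{Lyons}. From now on $G=\T_3$, and we keep only the notation of \S\ref{sec:tools}.

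\begin{defn}[Port labelings]
A \emphd{port labeling} $\sigma$ gives each vertex a bijection from its three edges to three colors, called its \emphd{ports}. An edge is \emphd{good} if its two ports agree, in which case this is its color. Otherwise it is \emphd{bad}, and the pair of its ports is its \emphd{type}. For fiid port labelings, $\beta(\sigma)$ denotes the density of the bad edges, and $\dist(\sigma,\sigma')$ is the probability that $\sigma$ and $\sigma'$ differ at $o$.
\end{defn}

An \emphd{$ab$-path} is a component, possibly a single vertex, of the graph of good edges colored $a$ or $b$. Let $e$ be a bad edge of type $\{a,b\}$, and let $x_1$ be its end with port $a$. Then $x_1$ is an end of its $ab$-path, which we denote by $P_e=x_1x_2\ldots$\,. Counting such paths by mass transport, as in the next lemma, is familiar from \cite{GP,Toth,GreApprox}.

\begin{Lemma}\label{lem:short}
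Let $\delta$ be the density of the bad edges $e$ of type $\{a,b\}$ for which $P_e$ has at most $n$ vertices. Then there is a fiid $\sigma'$ with $\beta(\sigma')\leq\beta(\sigma)-\delta/5$ and $\dist(\sigma,\sigma')\leq n\delta$. Consequently, there are fiid port labelings with arbitrarily small $\beta$.
\end{Lemma}

\begin{proof}
Swapping the ports $a$ and $b$ at all vertices of a finite path $P_e$ makes $e$ good and keeps the edges of $P_e$ good. The only other edge affected is an edge $e'$ at the far end, which was already bad. The map $e\mapsto e'$ is at most two-to-one, so each pair $\{e,e'\}$ meets at most four other such pairs. Performing the swaps for the local minima proves the first claim.

The edges $e$ for which $P_e$ has more than $n$ vertices have density at most $2/n$, since each $ab$-path equals $P_e$ for at most two edges $e$. Taking the most frequent type and $n=\lceil12/\beta(\sigma)\rceil$, we get $\beta(\sigma')\leq\frac{29}{30}\beta(\sigma)$. Start from independent uniform ports and iterate.
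\end{proof}

These steps may change a constant fraction of the tree each time, so they need not converge. The next lemma makes the same progress at a summable cost.

\begin{Lemma}\label{lem:improve}
There are constants $\beta_0,\gamma,C>0$ such that if $\sigma$ is fiid and $0<\beta\coloneqq\beta(\sigma)\leq\beta_0$, then some fiid $\sigma''$ satisfies $\beta(\sigma'')\leq(1-\gamma)\beta$ and $\dist(\sigma,\sigma'')\leq C\beta^{1/4}$.
\end{Lemma}

Start with $\beta\leq\beta_0$ and iterate Lemma~\ref{lem:improve}. By the Borel--Cantelli lemma the labelings converge, and the limit has no bad edges. This proves Theorem~\ref{theo:tree}.

It remains to prove the lemma. Let $\{a,b\}$ be a type of density at least $\beta/3$, and let $c$ be the third color. We first recolor a few $ab$-paths at random, which makes the $ac$- and $bc$-paths behave like random walks. We then use these paths to merge bad edges, three into two. Set
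\[
\eta\coloneqq\beta^{1/4},\qquad M\coloneqq\lceil\beta^{-1/2}\rceil,\qquad N\coloneqq\lceil KM/\eta\rceil.
\]
Here $K$ is a large absolute constant, and $\beta_0$ is small in terms of $K$. Implied constants do not depend on $K$.

Declare the labels that determine $\sigma$ to be old, and write $\P'$ for probability conditioned on them. Let $F$ be the graph of edges with no port $c$. If the edge with port $c$ at $v$ is good, let $v^\ast$ be its other end; otherwise let $v^\ast=v$. The involution $v\mapsto v^\ast$ preserves densities, and its fixed points have density $O(\beta)$.

\subsection{Random recoloring}

Cut each good edge of color $a$ or $b$ independently with probability $\beta$. This breaks the $ab$-paths into finite segments. On each segment, independently with probability $\eta$, swap the ports $a$ and $b$; the coin is tossed at the vertex with the smallest name. Call the result $\tau$. Only cut edges can become bad, so
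\[
\beta(\tau)\leq(1+3\eta)\beta\qquad\text{and}\qquad\dist(\sigma,\tau)\leq\eta.
\]
Under $\P'$, a $\sigma$-good edge of $F$ is $\tau$-good of color $a$ with probability at least $\eta/2$, and the same holds for $b$. The bad edges of type $\{a,b\}$ in $\tau$ have density at least $\beta/6$.

Call such an edge $e$ \emph{long} if its path $P_e$ in $\tau$ has more than $8N$ vertices. If the ones that are not long have density at least $\beta/12$, then Lemma~\ref{lem:short} applied to $\tau$ finishes the proof, because $N\beta=O(K\beta^{1/4})$. So assume that the long edges have density at least $\beta/12$.

The initial segments $x_1\ldots x_{4N}$ of the paths $P_e$ of the long edges are pairwise disjoint. None of them contains the end with port $b$ of a long edge. Indeed, that vertex is an end of its $ab$-path, so it would have to be the first vertex of the segment, and then two of its edges would be bad and the path would be trivial.

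\emph{Activate} each long edge independently with probability $1/2$. For an active edge $e$, choose $k\in\{2,4,\dots,2N\}$ uniformly and swap $a$ and $b$ at $x_1,\dots,x_k$. This makes $e$ good and $x_kx_{k+1}$ bad. Call the resulting labeling $\sigma'$. Then $\beta(\sigma')=\beta(\tau)$ and $\dist(\tau,\sigma')=O(N\beta)$.

The path $x_k\ldots x_{k+2M}$ is the \emphd{track} of $e$, and its vertices are \emphd{marked}. For $k<j\leq k+2M$, we call $x_j$ an \emphd{$a$-vertex} if $j$ is odd and a \emphd{$b$-vertex} if $j$ is even. The letter records the port of $x_j$ on the edge $x_{j-1}x_j$. The $M$ pairs $(x_j,x_{j+1})$ with $j$ odd and $k<j<k+2M$ are the \emphd{central pairs} of the track.

No port $c$ has changed, and all the random choices were made within components of $F$. Hence:
\begin{equation}\label{eq:indep}
\text{under $\P'$, the ports of $\sigma'$ and the tracks in distinct components of $F$ are independent.}
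\end{equation}
Let $\mu(v)$, $q_a(v)$, and $q_b(v)$ be the $\P'$-probabilities that $v$ is marked, an $a$-vertex, and a $b$-vertex. The tracks have density $\alpha\in[\beta/24,\beta]$. Putting $s\coloneqq\E\mu(o)=(2M+1)\alpha$, we have
\begin{equation}\label{eq:marks}
s=\Theta(\beta^{1/2}),\qquad\E q_a(o)=\E q_b(o)\geq s/3,\qquad q_a,q_b\leq\mu\leq\frac{M+1}{2N}\leq\frac\eta K.
\end{equation}

\subsection{Hitting the tracks}

From now on, goodness and colors refer to $\sigma'$ unless stated otherwise. Let $h_a(y)$ be the $\P'$-probability of the following event $\mathcal E_a(y)$: there is a path of good edges colored $a,c,\dots,a,c$, possibly of length zero, that starts at $y$, ends at an $a$-vertex, and has no other marked vertex. Define $\mathcal E_b(y)$ and $h_b(y)$ in the same way with $b$ in place of $a$. These events involve only the components of $F$ that lie on the side of $y$ of the edge with port $c$ at $y$.

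\begin{Lemma}\label{lem:hit}
Let $h$ be $h_a$ or $h_b$, and let $\bar h\coloneqq\E h(o)$. Then $\bar h\geq1/40$. Moreover, if $g$ is fiid with $0\leq g\leq10\eta/K$ and $\E g(o)\leq10s$, then $\ip{g,|h-\bar h|}=O(s/\sqrt K)$.
\end{Lemma}

\begin{proof}
We treat $h=h_a$; the other case is identical. For $yw\in F$ and $z=w^\ast\neq w$, put
\[
\kappa(y,z)\coloneqq\P'[\,yw\text{ is good of color $a$, and $y$ and $w$ are unmarked}\,].
\]
Put $\kappa(y,z)\coloneqq0$ for all other pairs. The row and column sums of $\kappa$ are at most $1$. By \eqref{eq:indep} and since $G$ is a tree,
\begin{equation}\label{eq:harm}
h(y)=q_a(y)+\sum_z\kappa(y,z)h(z).
\end{equation}
Multiplying by $h(y)$ and using mass transport, we get
\begin{equation}\label{eq:energy}
\tfrac12\E\sum_z\kappa(o,z)(h(o)-h(z))^2\leq\|h\|^2-\E\sum_z\kappa(o,z)h(o)h(z)=\ip{q_a,h}\leq s.
\end{equation}

Suppose that all edges at $w$ are $\sigma$-good, and let $y$ be one of the two $F$-neighbors of $w$. With probability at least $\eta/2$, the edge $yw$ is $\tau$-good of color $a$. Given $\tau$, with probability at least $1/4$ neither $y$ nor $w$ lies on the segment $x_1\ldots x_{4N}$ of an active edge. Hence $\kappa(y,w^\ast)\geq\eta/8$. The remaining vertices $w$ have density $O(\beta)$. Comparing each neighbor of $w$ with $w^\ast$ and using \eqref{eq:energy}, we obtain
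\[
18\|h\|^2-2\|A_Gh\|^2=\E\sum_{y,y'\sim o}(h(y)-h(y'))^2=O(\beta+s/\eta)=O(s/\eta).
\]
Since $\|A_G\|=2\sqrt2$ on $\ell^2(V)$, the left-hand side is at least $2\|h-\bar h\|^2$ by \eqref{eq:gap}. As $\|g\|^2\leq100s\eta/K$, the second claim follows from the Cauchy--Schwarz inequality.

For the first claim, let $\nu(z)\coloneqq1-\sum_y\kappa(y,z)$. Taking expectations in \eqref{eq:harm} gives $\E q_a(o)=\ip{\nu,h}$. Let $g(z)$ be the sum of $\mu$ over the ten vertices within distance $2$ of $z$. Then
\[
\nu(z)\leq\P'[z\text{ or }z^\ast\text{ is an end of a bad edge}]+g(z),
\]
and the first term has expectation $O(\beta)$. By \eqref{eq:marks} and the second claim,
\[
s/3\leq O(\beta)+10s\bar h+O(s/\sqrt K).
\]
So $\bar h\geq1/40$ when $K$ is large and $\beta$ is small.
\end{proof}

\subsection{Merging bad edges}

An \emphd{$a$-link} is a path of good edges colored $c,a,c,\dots,a,c$ (possibly a single edge) whose ends are $a$-vertices and whose inner vertices are unmarked. Define $b$-links similarly. Distinct $a$-links are vertex-disjoint, because each is a component of the graph formed by the good edges of color $c$ and the good edges of color $a$ with unmarked ends. The same holds for $b$-links.

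Call a central pair $(v,w)$ \emph{linked} if $v$ is an end of an $a$-link and $w$ is an end of a $b$-link. If $v^\ast\neq v$ and $w^\ast\neq w$, this means that $\mathcal E_a(v^\ast)$ and $\mathcal E_b(w^\ast)$ hold. By \eqref{eq:indep}, these two events and the event that $(v,w)$ is central are independent under $\P'$. Also,
\[
h_a(v^\ast)h_b(w^\ast)\geq\bar h_a\bar h_b-|h_a(v^\ast)-\bar h_a|-|h_b(w^\ast)-\bar h_b|.
\]
Each $a$-vertex and each $b$-vertex lies in exactly one central pair. So Lemma~\ref{lem:hit}, with $g(v)=q_a(v^\ast)$ and with $g(v)=q_b(v^\ast)$, shows that the linked pairs have density at least
\[
\frac1{40^2}\cdot\frac s3-O(s/\sqrt K)-O(\beta)\geq\frac s{10^4}.
\]
Let $t\coloneqq\lceil10^5/s\rceil=O(M)$. By disjointness and mass transport, the ends of links with more than $t$ vertices have density at most $4/t$. A \emphd{gadget} is a linked pair whose two links have at most $t$ vertices each. Thus gadgets have density at least $s/10^5$.

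The \emph{support} of a gadget $(v,w)$ is the union of its two links, the track of $(v,w)$, and the tracks of the far ends $v'$ and $w'$ of the links. These three tracks are distinct and the two links are disjoint, since $G$ is a tree and tracks contain no edges of color $c$. Modify $\sigma'$ on the support in two steps.

First, move the bad edge of each track forward. On the track of $(v,w)$, swap $a$ and $b$ at the vertices from $x_{k+1}$ to $v$ inclusive. Its bad edge is now $vw$, with port $a$ at $v$ and port $b$ at $w$. On the track of $v'$, swap $a$ and $b$ at the vertices strictly between its first vertex and $v'$. Its bad edge is now the one just before $v'$, with port $a$ at $v'$. Do the same for $w'$, where the port is $b$.

Second, swap $a$ and $c$ at all vertices of the $a$-link, and swap $b$ and $c$ at all vertices of the $b$-link. The edges of the links stay good. Besides these, only the three bad edges are affected, and $vw$ now has port $c$ at both ends.

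The number of bad edges has therefore dropped from three to two. Every edge affected has both ends in the support, so gadgets with disjoint supports can be used simultaneously.

Each link belongs to at most two gadgets. Hence an unmarked vertex lies in at most four supports. A track lies in at most $3M$ supports: at most $M$ through its central pairs and at most $2M$ through links ending on it. So each support meets at most $9M+8t=O(M)$ others. The local minima form a family of gadgets with disjoint supports, of density $\Omega(s/M)=\Omega(\beta)$ and at most $\alpha\leq\beta$. Let $\sigma''$ be the result of using them all. Then
\[
\beta(\sigma'')\leq(1+3\eta)\beta-\Omega(\beta)\qquad\text{and}\qquad\dist(\sigma,\sigma'')\leq\eta+O(N\beta)+O(M\beta)=O(K\beta^{1/4}).
\]
This proves Lemma~\ref{lem:improve}, and with it Theorem~\ref{theo:tree}.

\end{document}
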